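# Positive closed currents of bidimension (1,1) are limits of holomorphic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive closed current of bidimension (1,1) on $\mathbb P^n$, or on a Stein manifold of dimension $n\ge3$, is a weak limit of positive multiples of holomorphic curves. This settles the case of curves in the Lelong–Demailly approximation problem on these manifolds. We show that the analogous statement fails on a rational projective threefold. We also answer a question of Ivashkovich: the continuity principle of Chirka and Stout for families of curves, continuous as currents, is false.

## 1. Introduction

In his study of the continuity principle, Ivashkovich [I] found that holomorphic curves behave very differently in the topology of currents and in the Gromov topology, because in the former their topological type may change. This raises a basic question: which currents are limits of holomorphic curves, once degree and genus are unrestricted?

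This is the case $p=1$ of a problem going back to Lelong [L] and Demailly [D1]. *On a Stein or projective manifold of dimension $n$, is every strongly positive closed current of bidimension $(p,p)$, subject to the necessary rationality condition on its class, a weak limit of analytic cycles with positive real coefficients?* For projective manifolds this is the Hodge conjecture for strongly positive currents, $\mathrm{HC}^+$. The following is known.

* For $p=n-1$ the answer is yes [L, D1]. Duval–Sibony [DS] and Guedj [G] added control of the supports.
* In higher codimension, wedge powers of suitable positive $(1,1)$-currents can be approximated; see Coman–Marinescu [CM].
* With coefficients of both signs, the projective statement is equivalent to the Hodge conjecture [D3, Ch. 13].
* $\mathrm{HC}^+$ fails on certain toric manifolds for $(p,n)=(2,4)$ (Babaee–Huh [BH]) and for all $2\le p\le n-2$ (Adiprasito–Babaee [AB]).

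To our knowledge the remaining case, $p=1$ and $n\ge3$, was open even for $\mathbb C^3$ and $\mathbb P^3$. In this bidimension positivity and strong positivity coincide.

**Theorem A.** *Let $X$ be either*

1. *$\mathbb P^n$, or more generally a product of Grassmannians, or*
2. *a Stein manifold of dimension $n\ge3$.*

*Then every positive closed current $T$ of bidimension $(1,1)$ on $X$ is a weak limit $T=\lim\lambda_k[C_k]$, where $\lambda_k>0$ and the $C_k$ are effective analytic 1-cycles. In case 2, each $C_k$ can be taken to be a regular fibre of a holomorphic map $h_k:X\to\mathbb C^{n-1}$.*

**Corollary.** *In case 2, every such $T$ is a weak limit of forms $(dd^cu_k)^{n-1}$ with $u_k$ smooth and plurisubharmonic. In case 1, let $\theta$ be a smooth real $(1,1)$-form, not necessarily closed. Then $\theta+(d\alpha)^{1,1}>0$ for some real 1-form $\alpha$ if and only if there is $c>0$ with $\int_C\theta\ge c\deg C$ for all algebraic curves $C$.*

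Some restriction on $X$ is necessary in the projective case.

**Theorem B.** *For every $n\ge3$ there is a rational projective $n$-fold carrying a positive closed current of bidimension $(1,1)$ whose class is a real combination of classes of curves, but which is not a limit of effective real 1-cycles.*

Finally, Ivashkovich found a gap in the proof of the Kontinuitätssatz of Chirka and Stout [CS], and asked whether its statement is nevertheless true [I, Problem 3]. It is not.

**Theorem C.** *There are a domain $D\subset\mathbb C^3$ and a family $(C_t)_{0\le t\le1}$ of compact bordered holomorphic curves, continuous both as currents and in the Hausdorff metric, with the following properties: $C_0\subset D$, all boundaries lie in a compact subset of $D$, and $C_1$ is not contained in the projection of the envelope of holomorphy of $D$.*

We do not control the supports in Theorem A, and we do not classify the projective manifolds on which it holds.

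**Idea of the proof of Theorem A.** Polyhedral approximation represents $T$ approximately by a smooth map $g$ from a Riemann surface $\Sigma$, with $\bar\partial g$ small in the mean. The genus of $\Sigma$ is uncontrolled, so we do not try to correct $g$ itself. Instead we smear its graph. For $X=\mathbb C^n$, the function $\log(r^2+|x-g(\sigma)|^2)$ on $\Sigma\times\mathbb C^n$ is almost plurisubharmonic, and its Levi form becomes positive after adding an area form of small mass pulled back from $\Sigma$. *Every area form on $\Sigma$ is closed*; this is where dimension one is used. The $n$-th power of the resulting Kähler form is a limit of complete intersection curves, which we project to $X$. No constant depends on $\Sigma$.

Concentrating mass near the diagonal is familiar from Demailly–Păun [DP]. Paying for a $\bar\partial$-error with a few poles is in the spirit of Donaldson [Do].

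## 2. Conventions and standard tools

In §§2–6, $X$ is connected and as in Theorem A. We call the two cases *projective* and *Stein*. In the Stein case, $\rho$ is a smooth strictly plurisubharmonic (psh) exhaustion function and $X_t=\{\rho<t\}$. We put $dd^c=\frac i\pi\partial\bar\partial$. A *weight* on a line bundle is a local potential $u$ of a metric $|\cdot|e^{-u}$.

Let $\mathcal P(X)$ be the cone of positive closed currents of bidimension $(1,1)$. The weak topology on it is metrizable. Let $\mathcal A(X)$ be the closure of the set of positive multiples of effective 1-cycles. It is a convex cone.

Call a real test form $\theta$ of type $(1,1)$ *admissible* if $\int_C\theta\ge0$ for every closed analytic curve $C\subset X$. By Hahn–Banach, $T\in\mathcal A(X)$ if and only if $\langle T,\theta\rangle\ge0$ for all admissible $\theta$.

We use three standard tools; see [D2, Ch. III and VIII] and [SZ].

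**(T1) $L^2$ estimates.** Let $L\to Y$ be a holomorphic line bundle with a weight $u$ that is a locally uniform limit of smooth strictly psh weights. Let $K$ be a compact subset of a holomorphically convex open set $Y'\Subset Y$, and let $\eta>0$.

(a) For some $q$, and hence for its multiples, there are finitely many holomorphic sections $S_l$ of $L^q$ on $Y'$ with $|q^{-1}\log\max_l|S_l|-u|<\eta$ on $K$.

(b) Suppose smooth sections $F_N$ of $L^N$ satisfy $|\bar\partial F_N|\le Ce^{Nu}$ on $Y'$. Then for large $N$ there are holomorphic sections $A_N$ on $Y'$ with $|A_N-F_N|\le e^{N(u+\eta)}$ on $K$.

Here (a) is the construction of peak sections, and (b) is the Hörmander–Demailly estimate followed by the mean value inequality.

**(T2) The Chern–Levine–Nirenberg inequality.** Let $u_j,u_j'$ be continuous psh functions bounded by $A$ on a coordinate ball. Let $R$ be a positive closed current and $\Theta$ a test form on that ball. Then
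$$\Big|\int\Theta\wedge\Big(\bigwedge_j dd^cu_j-\bigwedge_j dd^cu'_j\Big)\wedge R\Big|\le C(A,\Theta)\,\mathbf M(R)\max_j\|u_j-u_j'\|_\infty,$$
where $\mathbf M$ denotes mass. We apply this to weights through a partition of unity.

**(T3) Averaging.** Let $\dim Y=m+1$, and let $P_j=\sum_lt_{jl}S_{jl}$ for $1\le j\le m$. Assume that for each $j$ the holomorphic sections $S_{jl}$ have no common zero. Choose the vectors $t_j$ independently, with smooth probability densities supported in the unit polydisc. Then $Z=\{P_1=\dots=P_m=0\}$ is almost surely a smooth curve, possibly empty, and
$$\mathbb E[Z]=\bigwedge_jdd^c\,\mathbb E\log|P_j|,\qquad \mathbb E\log|P_j|=\log\max_l|S_{jl}|+O(1).$$
The $O(1)$ depends only on the number of sections and on an upper bound for the densities.

Applying (T3) to high powers of the sections in (T1a), and then using (T2), gives:

**(T4)** If $u$ is smooth and strictly psh and $\dim Y=m+1$, then on the interior of $K$ the form $(dd^cu)^m$ is a weak limit of positive multiples of effective 1-cycles.

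**Lemma 2.1.** *In the Stein case, let $C$ be an effective 1-cycle in $X_t$, and let $t'<t$. Then on $X_{t'}$ the current $[C]$ is a weak limit of regular fibres of holomorphic maps $X\to\mathbb C^{n-1}$. In particular, an admissible form supported in $X_t$ is admissible on $X_t$.*

*Proof.* Normalize $C$, repeating components according to their multiplicities. Restrict to the compact bordered surface over $\{\rho\le t''\}$, for a generic $t''\in(t',t)$. Since $n\ge3$, general position [F2, Ch. 8] approximates its map to $X$ by holomorphic embeddings. We may therefore assume that $C$ is a smooth closed curve in $X_{t'}$. Its normal bundle is trivial, since $C$ has no compact components.

By Forster–Ramspott [FR], a closed submanifold of a Stein manifold, of less than half the dimension and with trivial normal bundle, is a complete intersection. So $C$ is a regular fibre of a holomorphic map $X_{t'}\to\mathbb C^{n-1}$. Approximate this map by global ones, using that $X_{t'}$ is Runge in $X$, and apply Sard's theorem. ∎

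## 3. Almost holomorphic surfaces

Let $B_t$, for $t\le7$, be concentric balls of radius $t$, relatively compact in a chart of $X$. Let $\omega$ be the Euclidean Kähler form of the chart. For a map $g$ from a Riemann surface to the chart, expressions such as $|dg|^2$, $|\bar\partial g|^2$ and $|\partial\bar\partial g|$ are conformally invariant densities.

**Proposition 3.1.** *Let $T\in\mathcal A(X)$ and $T'\in\mathcal P(X)$ agree outside $\overline B_1$. Then there are Riemann surfaces $\Sigma_k$, possibly disconnected, proper smooth maps $g_k:\Sigma_k\to X$, and numbers $\lambda_k>0$ such that:*

1. *$\lambda_k(g_k)_*[\Sigma_k]\to T'$;*
2. *$g_k$ is holomorphic outside $g_k^{-1}(\overline B_5)$;*
3. *with integrals taken over $g_k^{-1}(B_6)$,*
$$\lambda_k\int|dg_k|^2=O(1),\qquad \lambda_k\int\big(|\bar\partial g_k|^2+|\partial\bar\partial g_k|\big)\to0.$$

*In the Stein case $\Sigma_k$ has no compact components.*

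*Proof.* We write $b$ for the boundary operator on currents.

**Step 1: an almost positive cycle.** Let $T_k=\lambda_k[C_k]\to T$. On $B_3$ we can write $T-T_k=bS_k$ with $\mathbf M(S_k)\to0$. Indeed, the masses of $T-T_k$ are locally bounded. By the homotopy formula, $T-T_k$ differs from its mollification at scale $\eta$ by the boundary of a current of mass $O(\eta)$. For fixed $\eta$ the mollification tends to zero smoothly, so the Poincaré lemma and a diagonal argument give $S_k$.

Take a cutoff $0\le\chi\le1$, supported in $B_2$ and equal to 1 near $\overline B_1$. Put
$$N_k=T_k+b(\chi S_k)+T'-T=(1-\chi)T_k+\chi T'+R_k .$$
Then $\mathbf M(R_k)\to0$. The current $N_k$ is closed, equals $T_k$ outside $B_2$, and tends to $T'$.

Choose $t\in(2,3)$ so that the sphere of radius $t$ meets every $C_k$ transversally at smooth points. Let $N_k'$ be the restriction of $N_k$ to $B_t$. The mass of a positive current of bidimension $(1,1)$ equals its pairing with $\omega$. Hence
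$$\mathbf M(N_k')=O(1),\qquad \mathbf M(N_k')-\langle N_k',\omega\rangle\to0. \tag{1}$$

**Step 2: parametrization.** In this step $k$ is fixed, and every approximation can be made as accurate as we wish.

Let $\Sigma^{\rm out}$ be the normalization of $C_k\setminus B_t$, with components repeated according to multiplicity. Attach to its boundary circles collars of small area in $\overline B_t$, ending on inscribed polygons. Subtract $\lambda_k$ times these collars from $N_k'$. Then (1) still holds, and $bN'_k=\lambda_k\Gamma$ for an integral polygonal cycle $\Gamma$.

There are real polyhedral chains $P$ in $B_3$ such that $\lambda_kP\to N'_k$ in the flat norm and $\lambda_k\mathbf M(P)\to\mathbf M(N'_k)$ [Fe, 4.1.23]. The flat norm of a polyhedral chain can be computed with polyhedral chains [Fe, 4.2.23]. Thus $bP-\Gamma=A+bA'$, where $A$ and $A'$ are polyhedral and have small mass. Subtracting $A'$ and a cone over the cycle $A$, we arrange that $bP=\Gamma$.

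On a fixed triangulation, $bP=\Gamma$ is a linear system with integer coefficients. So we may also assume that $P$ has rational coefficients. Let $\ell$ be a common denominator.

Take the oriented triangles of $\ell P$, repeated according to multiplicity, together with $\ell$ copies of the collared surface $\Sigma^{\rm out}$. After subdivision their boundary edges cancel in pairs. Gluing paired edges gives an oriented surface $\Sigma$ without boundary and a proper locally Lipschitz map $f:\Sigma\to X$. Replace $\lambda_k$ by $\lambda=\lambda_k/\ell$.

Smooth $f$ by a perturbation that is small in $C^0\cap W^{1,2}$ and supported in $f^{-1}(B_3)$. Choose a smooth metric $\gamma_0$ on $\Sigma$ that is conformal on the unchanged holomorphic part. Over the chart, give $\Sigma$ the conformal structure of $f^*ds^2+\tau\gamma_0$, where $\tau>0$. On the unchanged part this is the old structure.

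On $f^{-1}(\overline B_3)$, the energy $\frac12\int|df|^2$ is at most the area of this metric. That area tends to the area of $f$ as $\tau\to0$. Moreover, $\frac12|df|^2-f^*\omega$ is a fixed positive multiple of $|\bar\partial f|^2$. By (1) we obtain, as $k\to\infty$,
$$\lambda f_*[\Sigma]\to T',\qquad\lambda\int_{f^{-1}(B_6)}|df|^2=O(1),\qquad \lambda\int|\bar\partial f|^2\to0,$$
with $f$ holomorphic outside $f^{-1}(\overline B_3)$.

Discard the compact components mapped into $B_6$ and, in the Stein case, all compact components. On these components a fixed Kähler form pulls back to an exact form. Their total energy is therefore $O(\int|\bar\partial f|^2)$, so the limits are unchanged.

**Step 3: second derivatives.** Choose a regular value $t'\in(4,5)$ of $|f|$, and let $\Sigma'=f^{-1}(\overline B_{t'})$. Every component of $\Sigma'$ has boundary. Let $h:\Sigma'\to\overline B_{t'}$ be the Euclidean harmonic map with the same boundary values as $f$, and put $w=h-f$.

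Integration by parts gives $\bar\partial h\perp\bar\partial w$ and $\|\partial w\|_2=\|\bar\partial w\|_2$. Hence $\|dw\|_2\le C\|\bar\partial f\|_2$. Next write $\omega=d\alpha$ with $\alpha$ bounded. Since $|w|\le10$, Stokes' formula gives
$$\Big|\int_{\Sigma'}|w|^2f^*\omega\Big|\le C\|dw\|_2\|df\|_2.$$
Together with $|df|^2\le2f^*\omega+C|\bar\partial f|^2$, these estimates yield
$$\lambda\int_{\Sigma'}\big(|dw|^2+|w|^2|df|^2\big)\to0. \tag{2}$$

Take a cutoff $0\le\chi'\le1$, supported in $B_4$ and equal to 1 near $\overline B_3$. Put $g=f+\chi'(f)w$ on $\Sigma'$ and $g=f$ elsewhere. Then $g(\Sigma')\subset\overline B_{t'}$ by convexity, which gives assertion 2.

Near $f^{-1}(\overline B_3)$ the map $g=h$ is harmonic. On the rest of $\Sigma'$, $f$ is holomorphic and $w$ is harmonic. Therefore, throughout $\Sigma'$,
$$|d(g-f)|\le C(|dw|+|w||df|),\qquad |\partial\bar\partial g|\le C(|df||dw|+|w||df|^2).$$
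For a fixed smooth 2-form $\Theta$ we also have
$$|g^*\Theta-f^*\Theta|\le C\big(|w||df|^2+|d(g-f)|(|df|+|dg|)\big).$$
Assertions 1 and 3 now follow from (2) and Cauchy–Schwarz. ∎

## 4. The diagonal as a zero locus

To smear a graph in a manifold, we need a substitute for the function $x-y$. Write the points of $X\times X$ as $(y,x)$, and let $\Delta$ be the diagonal.

**Proposition 4.1.** *There are a holomorphic vector bundle $E$ of rank $n$ on $X\times X$, a section $s$, and sections $\xi_1,\dots,\xi_m$ spanning $E$ everywhere, with the following properties.*

1. *The zero cycle of $s$ is $\mu\Delta$ for an integer $\mu\ge1$.*
2. *Let $F$ be the kernel of the surjection $\mathcal O^{m+1}\to E$ given by $a\mapsto a_0s-\sum_{j\ge1}a_j\xi_j$. For every coordinate ball $B$, the restriction $F|_{B\times X}$ is isomorphic to the pullback of a bundle on the second factor.*

*Proof in the projective case.* Consider a Grassmannian of subspaces of $V$, with tautological bundles $S$ and $Q$. Take $E=\operatorname{Hom}(S_x,Q_y)$, and let $s$ be the composition $S_x\to V\to Q_y$. It vanishes transversally, exactly on $\Delta$. Let the $\xi_j$ come from a basis of $\operatorname{End}V$.

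Trivialize $Q$ over $B$. Our surjection factors as
$$\mathbb C^{m+1}\to\operatorname{Hom}(V,Q_y)\to E.$$
The first map is surjective and depends only on $y$. The second depends only on $x$. Splitting the first map holomorphically over $B$ gives property 2. For products of Grassmannians, take direct sums.

*Proof in the Stein case.* Finitely many spanning sections always exist. Property 2 follows from Grauert's Oka principle on $B\times X$. So we only need to construct $E$ and $s$. We take $\mu=(n-1)!$, as in Boratyński's algebraic construction [Bo]. Recall that $X$ has the homotopy type of a CW complex of dimension at most $n$.

*The local model.* By obstruction theory and Grauert's principle, $TX\cong\mathcal O\oplus Q$ for some holomorphic bundle $Q$. By Docquier–Grauert, a Stein neighbourhood $\mathcal N$ of $\Delta$ is biholomorphic to a fibrewise convex neighbourhood of the zero section of $TX$. Let $\pi:\mathcal N\to X$ be the projection. The section $s_0(t,q)=(t^\mu,q)$ of $\pi^*TX$ has zero cycle $\mu\Delta$. Locally, $|s_0|\ge c\operatorname{dist}(\cdot,\Delta)^\mu$.

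*The bundle.* The space $X\times X$ has homotopy dimension at most $2n$. By Hopf's theorem, the class $\{\Delta\}\in H^{2n}(X\times X;\mathbb Z)$ is the pullback of the generator under a map $\varphi:X\times X\to S^{2n}$. By Bott's theorem, $S^{2n}$ carries a bundle $\beta$ whose class $c_n$ is $\mu$ times the generator.

The bundle $\mathrm{pr}_1^*TX\oplus\varphi^*\beta$ is stably equivalent to a bundle $E$ of rank $n$. Since $H^{2n}(X)=0$, we have $c_n(E)=\mu\{\Delta\}$. The map $\varphi|_{\mathcal N}$ is null-homotopic. Hence $E|_{\mathcal N}$ is stably isomorphic to $\pi^*TX$, and therefore isomorphic to it, as we are in the stable range. By Grauert's principle, $E$ and this isomorphism can be taken holomorphic.

*A continuous section.* The obstructions to extending the germ of $s_0$ along $\Delta$ without further zeros lie in
$$H^{i+1}(X\times X,\Delta;\pi_i(S^{2n-1})).$$
These groups vanish unless $i+1=2n$. In that degree the group injects into $H^{2n}(X\times X;\mathbb Z)$, because $H^{2n-1}(X)=0$. The obstruction maps to $c_n(E)-\mu\{\Delta\}=0$. So a continuous extension $s'$ exists.

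*A holomorphic section.* By Cartan's Theorem B, there is a global holomorphic section $s_1$ such that $s_1-s_0$ vanishes to order $\mu+1$ on $\Delta$. Near $\Delta$ and off $\Delta$ we have $|s_1-s_0|<|s_0|$. Interpolating there, we may assume that $s'=s_1$ near $\Delta$.

Choose holomorphic sections $\sigma_1,\dots,\sigma_N$ that vanish to order $\mu+1$ on $\Delta$ and span $E$ off $\Delta$. For example, embed $X$ in a Euclidean space and take the sections $(x_i-y_i)^{\mu+1}\xi_j$. The set
$$\mathcal Z=\Big\{(z,t)\in(X\times X)\times\mathbb C^N:\ z\in\Delta\ \text{ or }\ s_1(z)+\sum t_i\sigma_i(z)\ne0\Big\}$$
is open, by the lower bound on $|s_0|$. Over $\Delta$ it is a holomorphic fibre bundle with fibre $\mathbb C^N$. Over the complement of $\Delta$ it is one with fibre $(\mathbb C^n\setminus0)\times\mathbb C^{N-n}$. Both fibres are Oka manifolds, and $s'$ gives a continuous section of $\mathcal Z$.

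For a holomorphic submersion onto a Stein space that is a stratified fibre bundle with Oka fibres, every continuous section is homotopic to a holomorphic one [F1, Theorem 1.4]. A holomorphic section $t(z)$ gives the required $s=s_1+\sum t_i\sigma_i$. ∎

## 5. Local modifications preserve approximability

**Theorem 5.1.** *If $T\in\mathcal A(X)$, and $T'\in\mathcal P(X)$ is smooth and equals $T$ outside $\overline B_1$, then $T'\in\mathcal A(X)$.*

Fix an admissible form $\theta$. We must show that $\langle T',\theta\rangle\ge0$.

In the projective case put $\chi\equiv1$. In the Stein case, shift $\rho$ so that $\operatorname{supp}\theta\cup\overline B_7\subset X_0$. Then put $\chi=\chi_0\circ\rho$, where $\chi_0$ is smooth, nonincreasing, equal to 1 on $(-\infty,3]$ and to 0 on $[4,\infty)$.

### 5.1 A smoothing of the diagonal

Let
$$W=\mathbb P(F)=\Big\{(y,x,[a])\in X\times X\times\mathbb P^m:\ a_0s(y,x)=\sum_{j\ge1}a_j\xi_j(y,x)\Big\}.$$
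This is a $\mathbb P^{m-n}$-bundle over $X\times X$. Let $p,e:W\to X$ be the projections to $y$ and to $x$, and let $L$ be the pullback of $\mathcal O(1)$. The fibres of $p$ have dimension $m$.

For small $r>0$ consider the weight
$$u_r=\max(\log|ra_0|,\log|a_1|,\dots,\log|a_m|).$$
For small rational $\varepsilon>0$, let $u_r^\varepsilon$ be the corresponding regularized maximum [D2, I.5.18]. It is a smooth psh weight within $\varepsilon$ of $u_r$.

The form $\nu=(dd^cu_r^\varepsilon)^m$ is a probability measure on $\mathbb P^m$. It vanishes wherever $u_r^\varepsilon$ is locally independent of one of the $m+1$ coordinates. So it is supported in $\{|a_j|\le2r|a_0|\text{ for all }j\ge1\}$.

On $W$ put
$$u=(1-\varepsilon)u_r^\varepsilon+\varepsilon\log\|a\|+\varepsilon\phi(x).$$
In the Stein case $\phi=\rho$. In the projective case $\phi$ is a smooth strictly psh weight on an ample bundle $H$, and $u$ is a weight on the $\mathbb Q$-line bundle $L+\varepsilon e^*H$. In both cases $dd^cu\ge0$, and $dd^cu$ is positive definite on the fibres of $p$.

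Define a test form on $X$ by integration along the fibres:
$$\theta_{r,\varepsilon}=\chi\cdot p_*\big((dd^cu)^m\wedge e^*\theta\big).$$
We claim that
$$\lim_{r\to0}\limsup_{\varepsilon\to0}\big|\langle T',\theta_{r,\varepsilon}\rangle-\mu\langle T',\theta\rangle\big|=0. \tag{3}$$
By (T2), replacing $u$ by $u_r^\varepsilon$ changes $\langle T',\theta_{r,\varepsilon}\rangle$ by $O_r(\varepsilon)$. After this replacement, the pairing equals
$$\int d\nu(a)\int_{Z_a}\chi(y)\,T'(y)\wedge\theta(x),$$
where $a_0=1$ and $Z_a$ is the zero cycle of $s-\sum a_j\xi_j$. As $(a_1,\dots,a_m)\to0$, the cycles $Z_a$ converge to $\mu\Delta$. This proves (3).

It therefore suffices to prove, for small $r$, that
$$\langle T',\theta_{r,\varepsilon}\rangle\ge-C_r\,\varepsilon. \tag{4}$$

### 5.2 Pulling back by an almost holomorphic map

Fix $r$ and $\varepsilon$. Take $(\Sigma,g,\lambda)=(\Sigma_k,g_k,\lambda_k)$ from Proposition 3.1. The constants in this subsection may depend on $r$ and $\varepsilon$, but not on $k$. In the Stein case we restrict $W$ from now on to $\{\rho(x)<3\}$.

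Let $Y=\{(\sigma,z)\in\Sigma\times W:g(\sigma)=p(z)\}$, and let $G:Y\to W$ be the projection. We give $Y$ a complex structure as follows.

* Outside $g^{-1}(\overline B_5)$ the map $g$ is holomorphic, so $Y$ has a natural complex structure there.
* Proposition 4.1(2) identifies $p^{-1}(B_7)$ with a product $B_7\times W_0$, so that $e$ and $L$ come from $W_0$. Over $g^{-1}(B_7)$ we give $Y$ the structure of $g^{-1}(B_7)\times W_0$.

The two structures agree on the overlap. Thus $Y$ is a holomorphic $\mathbb P^{m-n}$-bundle over $\Sigma\times X$, or over $\Sigma\times X_3$ in the Stein case. It has dimension $m+1$. The map $e:Y\to X$ is holomorphic, and $G^*L$ is a holomorphic line bundle, which we again call $L$.

**Lemma 5.2.** *There are smooth 2-forms $\kappa=\kappa_k\ge0$ on $\Sigma$, supported in $g^{-1}(B_6)$, such that $\lambda\int\kappa\to0$ and*
$$\Omega:=dd^c(u\circ G)+\kappa\ge0\quad\text{on }Y.$$
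*Moreover,*
$$\lambda\int_Y\chi(g)\,\Omega^m\wedge e^*\theta\longrightarrow\langle T',\theta_{r,\varepsilon}\rangle\qquad(k\to\infty). \tag{5}$$

*Proof.* Only the product region over $g^{-1}(\overline B_5)$ needs estimates. There $G=g\times\mathrm{id}$. Use a local coordinate $\sigma$ on $\Sigma$, and finitely many fixed charts and trivializations on $W_0$. Put
$$A=|g_\sigma|+|g_{\bar\sigma}|,\qquad \beta=A|g_{\bar\sigma}|+|g_{\sigma\bar\sigma}|.$$
Then $\beta\,i\,d\sigma\wedge d\bar\sigma$ is a globally defined density. By Proposition 3.1(3) and Cauchy–Schwarz, its integral is $o(1/\lambda)$.

Let $\Omega_0$ be the pullback of $dd^cu$ by the complex-linear part of $dG$. As a Hermitian form on vectors $\tau\partial_\sigma+V$, with $V$ tangent to $W_0$, it satisfies
$$\Omega_0\ge0,\qquad\Omega_0\ge c|V|^2-CA^2|\tau|^2 .$$
By the chain rule, each of the forms $dd^c(u\circ G)-\Omega_0$ and $G^*dd^cu-\Omega_0$ has:

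* no purely vertical component;
* mixed components of size $O(|g_{\bar\sigma}|)$;
* a $d\sigma\wedge d\bar\sigma$ component of size $O(\beta)$.

In particular,
$$dd^c(u\circ G)\ge\Omega_0-C|g_{\bar\sigma}||\tau||V|-C\beta|\tau|^2.$$
Fix a large constant $C_1$. If $|V|\ge C_1A|\tau|$, the middle term is absorbed by $\Omega_0$. Otherwise it is $O(\beta|\tau|^2)$. Hence $dd^c(u\circ G)\ge-C'\beta\,i\,d\sigma\wedge d\bar\sigma$. Take for $\kappa$ a smooth majorant of $C'\beta\,i\,d\sigma\wedge d\bar\sigma$ with integral $o(1/\lambda)$.

Now expand the top-degree form $\big(\Omega^m-(G^*dd^cu)^m\big)\wedge e^*\theta$. Each nonzero term contains $d\sigma$ and $d\bar\sigma$ exactly once, and contains either $\kappa$ or one of the error components listed above. A mixed error component must be accompanied by one other mixed component, which is $O(A)$. So the integral of this form over a fibre is $O(\beta\,i\,d\sigma\wedge d\bar\sigma+\kappa)$.

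The left side of (5) therefore equals $\lambda\int_\Sigma g^*\theta_{r,\varepsilon}+o(1)$. Proposition 3.1(1) finishes the proof. ∎

### 5.3 Proof of (4) in the projective case

Here $\Sigma$ and $Y$ are compact. Increase $\kappa$ by an arbitrarily small positive area form, so that its integral over each component of $\Sigma$ is rational. Then $\Omega$ is a Kähler form, and it is the curvature of a $\mathbb Q$-line bundle. By (T4), $\Omega^m$ is a limit of positive multiples of effective 1-cycles in $Y$. Their direct images under $e$ are effective cycles in $X$.

Since $\theta$ is admissible, the left side of (5) is nonnegative. Thus $\langle T',\theta_{r,\varepsilon}\rangle\ge0$.

### 5.4 Proof of (4) in the Stein case

Now we must also keep the boundaries of the projected curves away from $\operatorname{supp}\theta$. As in the support control of [DS], we make one term of each defining equation dominate near the boundary.

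**Modified weights.** On the compact set $\{3\le\rho(y)\le6,\ \rho(x)\le2\}$ the section $s$ has no zeros. So for small $r$ we have $u_r=\max_{j\ge1}\log|a_j|$ on the part of $W$ above this set.

Choose $\delta=C_r\varepsilon$ such that $|u-u_r|\le\delta/2$. Put
$$v=\delta(\rho(y)-2),\qquad U_j=\max(u,\ \log|a_j|+v)\quad(1\le j\le m).$$
Where $\rho(x)\le2$, we have
$$\log|a_j|+v\le u-\delta/2\quad\text{if }\rho(y)\le1, \tag{6}$$
$$\max_{j\ge1}\log|a_j|+v\ge u+\delta/2\quad\text{if }3\le\rho(y)\le6, \tag{7}$$
$$0\le U_j-u\le5\delta\quad\text{if }\rho(y)\le6. \tag{8}$$

Since $\Sigma$ has no compact components, there is a smooth function $w$ on $\Sigma$ with $dd^cw=\kappa$. Let $\tilde u,\tilde v,\tilde U_j$ be obtained from $u,v,U_j$ by pulling back under $G$ and adding $w$. Then $dd^c\tilde u=\Omega$. Adding a small strictly subharmonic function on $\Sigma$ makes $\tilde u$ strictly psh, so (T1) applies to $\tilde u$.

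Write $\Sigma(t)=\{\rho\circ g<t\}$ and $\Sigma^+=\{\rho\circ g>0\}$. Over $\Sigma^+$, the map $G$ and the sections $a_j$ are holomorphic, $w$ is harmonic, and $\tilde v$ is a subharmonic function of $\sigma$. Together with (6), this shows that $\tilde U_j$ is a continuous psh weight over $\Sigma\times X_2$.

**Claim.** For each fixed $k$,
$$\int_Y\chi(g)\,dd^c\tilde U_1\wedge\dots\wedge dd^c\tilde U_m\wedge e^*\theta\ge0. \tag{9}$$

*Proof.* Let $\tau\in(3,4)$ be a regular value of $\rho\circ g$ such that $\bigwedge_j dd^c\tilde U_j$ has no mass over the compact real curve $\gamma=\{\rho\circ g=\tau\}$. Almost every $\tau$ qualifies. Let $K$ and $Y'$ be the parts of $Y$ over $\overline{\Sigma(5)}\times\overline X_1$ and over $\Sigma(6)\times X_2$. Fix $0<\eta<\delta/4$.

Apply (T1a) on $Y$ and on $\Sigma^+$. We obtain an integer $q$, finitely many holomorphic sections $S_l$ of $L^q$, and finitely many holomorphic functions $c_l(\sigma)$, such that
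$$\Big|\tfrac1q\log\max_l|S_l|-\tilde u\Big|<\eta\ \text{ on }K,\qquad \Big|\tfrac1q\log\max_l|c_l|-\tilde v\Big|<\eta\ \text{ on }\{\tfrac12\le\rho\circ g\le6\}.$$

Let $0\le\zeta\le1$ be a cutoff on $\Sigma$, supported in $\{\rho\circ g>\frac12\}$ and equal to 1 on $\{\rho\circ g\ge1\}$. By (6),
$$\bar\partial\big(\zeta\,(a_j^qc_l)^N\big)=O(e^{Nq\tilde u})\quad\text{on }Y'.$$
So for large $N$, (T1b) gives holomorphic sections $A_{jl}$ of $L^{Nq}$ with
$$|A_{jl}-\zeta\,(a_j^qc_l)^N|\le e^{Nq(\tilde u+\eta)}\quad\text{on }K.$$
It follows that, for large $N$,
$$\Big|\tfrac1{Nq}\log\max_l\big(|A_{jl}|,|S_l|^N\big)-\tilde U_j\Big|\le4\eta\quad\text{on }K. \tag{10}$$
The upper bound is immediate. For the lower bound, use the $A_{jl}$ where $\log|a_j|+\tilde v\ge\tilde u+3\eta$, and the $S_l$ elsewhere.

Consider the sections
$$P_j=\sum_lt_{jl}A_{jl}+\sum_lt'_{jl}S_l^N,$$
with coefficients in the unit polydisc, subject to the condition
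$$\Big|\sum_lt_{jl}c_l^N\Big|\ge N^{-2}\max_l|c_l|^N\quad\text{everywhere on }\gamma. \tag{11}$$

This condition excludes a set of coefficients of measure $O(1/N)$. To see this, cut $\gamma$ into $O(N^3)$ arcs of length at most $N^{-3}$. On each arc the vector $(c_l^N)_l$, divided by its norm at one point of the arc, varies by $O(N^{-2})$. So each arc excludes a set of measure $O(N^{-4})$.

We may therefore choose the $P_j$ independently, with smooth densities that are bounded independently of $N$ and supported where (11) holds.

At any point of $K$ over $\gamma$, inequality (7) provides an index $j$ for which
$$|P_j|\ge N^{-2}e^{Nq(\tilde u+\delta/2-\eta)}-Ce^{Nq(\tilde u+\eta)}.$$
This is positive for large $N$. Hence the curve $\{P_1=\dots=P_m=0\}$ has no points over $\gamma\times\overline X_1$. Its part $Z$ over $\Sigma(\tau)\times X_1$ is thus mapped properly to $X_1$ by $e$. So $e_*[Z]$ is an effective 1-cycle in $X_1$, and Lemma 2.1 gives $\int_Ze^*\theta\ge0$.

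Take expectations, let $N\to\infty$, and then let $\eta\to0$. By (T3), (10) and (T2), the normalized expected currents converge to $\bigwedge_j dd^c\tilde U_j$ on the interior of $K$. The limit has no mass over $\gamma$, so
$$\int_{Y|_{\Sigma(\tau)}}\bigwedge_jdd^c\tilde U_j\wedge e^*\theta\ge0 .$$
Integrating against $-\chi_0'(\tau)\,d\tau$ gives (9). ∎

**Comparison.** By (6), the integrands in (9) and (5) agree over $\Sigma(1)$. Over $\Sigma^+$ the map $g$ is holomorphic and $w$ is harmonic. So $\lambda$ times the difference of the two integrals equals
$$\int_W\chi_1(y)\,e^*\theta\wedge\Big(\bigwedge_jdd^cU_j-(dd^cu)^m\Big)\wedge p^*\big(\lambda g_*[\Sigma]\big).$$
Here $\chi_1$ is a fixed test function, supported in $\{0<\rho<5\}$ and equal to $\chi$ on $\{\rho\ge1\}$.

On $\{\rho>0\}$, the currents $\lambda g_*[\Sigma]$ are positive and closed, and their masses are locally bounded uniformly in $k$. The local weights are bounded uniformly in $\varepsilon$. By (8) and (T2), the difference is $O_r(\varepsilon)$, uniformly in $k$.

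Now (9) and (5) give (4). This completes the proof of Theorem 5.1. ∎

## 6. Proof of Theorem A and the Corollary

**Lemma 6.1.** *Let $T_0,T_1\in\mathcal P(X)$ be smooth and strictly positive. Suppose that $T_1-T_0=dd^cU$ for a smooth real form $U$ with compact support. If $T_0\in\mathcal A(X)$, then $T_1\in\mathcal A(X)$.*

*Proof.* Write $U=\sum_{i=1}^IU_i$, with each $U_i$ supported in the ball $B_1$ of some chart. For large $N$, all the forms
$$T_0+\frac lN\,dd^cU+\frac1N\sum_{i\le j}dd^cU_i\qquad(0\le l<N,\ 0\le j\le I)$$
are positive. They lead from $T_0$ to $T_1$ by finitely many applications of Theorem 5.1. ∎

In both cases of Theorem A, finitely many holomorphic vector fields span $TX$. Compose their flows, and average the pullbacks of $T$ over small complex times with a smooth density. This approximates $T$ by smooth positive closed forms on any relatively compact open set.

**The projective case.** The case $n=1$ is trivial, so let $n\ge2$. After smoothing and adding a small strictly positive closed form, we may assume that $T$ is smooth and strictly positive.

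The class of $T$ is a combination, with positive coefficients, of classes of lines in the factors of $X$. Let $T_0$ be the average of this combination of lines over the product of the unitary groups. Then $T_0\in\mathcal A(X)$. It is smooth because it is invariant. It is strictly positive because the isotropy representation of each factor is irreducible. The $dd^c$-lemma and Lemma 6.1 give $T\in\mathcal A(X)$.

**The Stein case.** Let $\theta$ be admissible. By Lemma 2.1, it remains admissible on a large sublevel set of $\rho$, where $T$ can be smoothed. Replacing $X$ by the components of that set, we may assume that $T$ is smooth. Choose the exhaustion $\rho$ so that $\operatorname{supp}\theta\subset X_0$.

Since $2n-2>n$, we have $H^{2n-2}(X,\mathbb R)=0$. So $T=dS$ for a real form $S$. The Dolbeault groups $H^{p,q}(X)$ vanish for $q\ge1$. Subtracting an exact form, we can therefore remove the components of $S$ of types $(n-3,n)$ and $(n,n-3)$. The $(n-2,n-1)$ component is then $\bar\partial$-closed, hence $\bar\partial$-exact. Thus $T=dd^cU$ for a smooth real form $U$.

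Let $\zeta$ be a compactly supported cutoff equal to 1 near $\{\rho\le1\}$. Let $\psi$ be a smooth convex function with $\psi=0$ on $(-\infty,0]$ and $\psi'>0$ on $(0,\infty)$. For $\varepsilon>0$ put
$$T_0=\big(dd^c(\varepsilon\rho+A\psi(\rho))\big)^{n-1},\qquad T_1=T_0+dd^c(\zeta U).$$
For large $A$, both forms are strictly positive. By (T4) and Lemma 2.1, $T_0\in\mathcal A(X)$. Lemma 6.1 then gives
$$0\le\langle T_1,\theta\rangle=\langle T,\theta\rangle+\varepsilon^{n-1}\int(dd^c\rho)^{n-1}\wedge\theta .$$
Letting $\varepsilon\to0$ gives $\langle T,\theta\rangle\ge0$. Hence $\mathcal P(X)=\mathcal A(X)$. The assertion about regular fibres follows from Lemma 2.1 and a diagonal argument. ∎

**Proof of the Corollary.** In the Stein case take
$$u_k=\tfrac12\lambda_k^{1/(n-1)}\log(|h_k|^2+\varepsilon_k),$$
where $C_k=h_k^{-1}(0)$ and $\varepsilon_k\to0$ sufficiently fast.

In the projective case, necessity follows from Stokes' formula. Conversely, suppose that no form $\theta+(d\alpha)^{1,1}$ is strictly positive. Hahn–Banach then gives a nonzero $T\in\mathcal P(X)$ with $\langle T,\theta\rangle\le0$. By Theorem A, this is incompatible with $\int_C\theta\ge c\deg C$ for all $C$. ∎

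## 7. Proof of Theorem B

Let $S\subset\mathbb P^3$ be a smooth quartic surface of Picard number one. Let $X$ be the blow-up of $\mathbb P^3$ along a smooth intersection of $S$ with a quintic. The strict transform of $S$ is isomorphic to $S$, and we denote it by the same letter. Its normal bundle is $\mathcal O_S(4-5)=\mathcal O_S(-1)$. The space $H^4(X,\mathbb R)$ is spanned by classes of curves.

Since $h^{1,1}(S)=20$, there is a Kähler form $\alpha$ on $S$ whose class is not proportional to the hyperplane class. Let $T$ be its direct image in $X$.

Suppose that $T=\lim(A_k+A'_k)$, where $A_k$ and $A'_k$ are effective real 1-cycles, $A_k$ lies in $S$, and $A'_k$ has no component in $S$. Passing to a subsequence, we may assume that $A'_k\to A'$, with $0\le A'\le T$. Thus $A'$ is carried by $S$ and directed by $TS$.

Choose a representative $\Theta$ of $c_1(\mathcal O_X(S))$ whose restriction to $S$ is negative. Then $\langle A',\Theta\rangle<0$ unless $A'=0$. On the other hand,
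$$\langle A',\Theta\rangle=\lim A'_k\cdot S\ge0.$$
So $A'=0$, and $A_k\to\alpha$ on $S$. The class of each $A_k$ in $S$ is proportional to the hyperplane class, which is a contradiction.

For $n>3$, take $T\times\{\mathrm{pt}\}$ in $X\times\mathbb P^{n-3}$. An approximation there would push forward to an approximation of $T$. ∎

## 8. Proof of Theorem C

We use the nodal cubic of [I, Example 4.1], with a domain whose envelope can be computed exactly. The point is that smoothing a node with parameter $s$ moves the boundary by $O(s)$, but moves the curve by about $\sqrt s$.

Let $\varphi(\zeta)=(\zeta^2-1,\zeta^3-\zeta)$. This is an immersion of $\mathbb C$ onto the cubic $\mathcal C=\{z_2^2=z_1^3+z_1^2\}$. Its only double point is $\varphi(\pm1)=0$. Put
$$\Phi(\zeta,\xi)=\varphi(\zeta)+\xi\,(2,3\zeta)\quad\text{on}\quad P=\{|\zeta|<4,\ |\xi|<\delta\}.$$
The Jacobian of $\Phi$ along $\xi=0$ equals 2. So for small $\delta$ the map $\Phi$ is locally biholomorphic. Moreover, two distinct points with the same image have their $\zeta$-coordinates within $1/4$ of $1$ and of $-1$, respectively. Hence $\Psi=\Phi\times\mathrm{id}$ is injective on the domain
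$$H=\{(\zeta,\xi,z_3)\in P\times\mathbb C:\ |z_3-\zeta|<\tfrac12\ \text{ or }\ |\zeta|>2\}.$$
Set $D=\Psi(H)$.

Expand a holomorphic function on $H$ in powers of $z_3-\zeta$. The series is entire in this variable when $|\zeta|>2$. By the maximum principle for its coefficients, it converges on all of $P\times\mathbb C$. Since $P\times\mathbb C$ is Stein, $(P\times\mathbb C,\Psi)$ is the envelope of holomorphy of $D$. Its projection lies within distance $C\delta$ of $\mathcal C\times\mathbb C$.

Start with the family
$$\{(\varphi(\zeta),(1-t)\zeta):|\zeta|\le3\},\qquad0\le t\le1.$$
Its first member lies in $D$, and all its boundaries lie in $D$. Its last member is the case $s=0$ of the family
$$\{z_2^2=z_1^3+z_1^2+s,\ \ |z_1+1|\le9,\ \ z_3=0\},\qquad 0\le s\le c\delta,$$
with which we continue.

The boundaries in the second family lie within $O(s)$ of $\varphi(\{|\zeta|=3\})\times\{0\}$. The domain $D$ contains a neighbourhood of this circle of radius comparable to $\delta$. So the boundaries stay in a compact subset of $D$ if $c>0$ is small, and $c$ can be chosen independently of $\delta$. The concatenated family is continuous as currents and, together with its boundaries, in the Hausdorff metric.

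The final curve contains the point $(0,\sqrt{c\delta},0)$. The branches of $\mathcal C$ at the origin are tangent to the lines $z_2=\pm z_1$. So this point is at distance at least $c'\sqrt\delta$ from $\mathcal C\times\mathbb C$. For small $\delta$ this exceeds $C\delta$, and the point lies outside the projection of the envelope. ∎

## References

[AB] K. Adiprasito, F. Babaee, *Convexity of complements of tropical varieties, and approximations of currents*, Math. Ann. 373 (2019); arXiv:1711.02045.

[BH] F. Babaee, J. Huh, *A tropical approach to a generalized Hodge conjecture for positive currents*, Duke Math. J. 166 (2017); arXiv:1502.00299.

[Bo] M. Boratyński, *A note on set-theoretic complete intersection ideals*, J. Algebra 54 (1978).

[CM] D. Coman, G. Marinescu, *On the approximation of positive closed currents on compact Kähler manifolds*, arXiv:1302.0292.

[CS] E. M. Chirka, E. L. Stout, *A Kontinuitätssatz*, Banach Center Publ. 31 (1995), 143–150.

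[D1] J.-P. Demailly, *Courants positifs extrémaux et conjecture de Hodge*, Invent. Math. 69 (1982), 347–374.

[D2] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[D3] J.-P. Demailly, *Analytic Methods in Algebraic Geometry*, International Press, 2012.

[Do] S. K. Donaldson, *The approximation of instantons*, Geom. Funct. Anal. 3 (1993).

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

[DS] J. Duval, N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. 79 (1995).

[F1] F. Forstnerič, *The Oka principle for sections of stratified fiber bundles*, Pure Appl. Math. Q. 6 (2010); numbering as in arXiv:0705.0591.

[F2] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

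[FR] O. Forster, K. J. Ramspott, *Analytische Modulgarben und Endromisbündel*, Invent. Math. 2 (1966).

[G] V. Guedj, *Approximation of currents on complex manifolds*, Math. Ann. 313 (1999), 437–474.

[I] S. Ivashkovich, *Discrete and continuous versions of the continuity principle*, J. Geom. Anal. 32 (2022), 226; arXiv:2112.05955.

[L] P. Lelong, *Éléments extrémaux sur le cône des courants positifs fermés*, Séminaire P. Lelong 1971–72, Lecture Notes in Math. 332.

[SZ] B. Shiffman, S. Zelditch, *Distribution of zeros of random and quantum chaotic sections of positive line bundles*, Comm. Math. Phys. 200 (1999).
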